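\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[The strong geometric lemma in low codimension]{The strong geometric lemma for intrinsic Lipschitz graphs of low codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\GL}{\operatorname{GLem}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
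\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an intrinsic Lipschitz graph of codimension $k \in \{1,\ldots,n\}$ in the Heisenberg group $\He^{n}$. We prove that the vertical $\beta$-numbers of $\Gamma$ satisfy a Carleson packing condition with exponent $2$ if $k < n$, and with exponent $4$ if $k = n$. Neither exponent can be lowered. This extends a theorem of Chousionis, Li, and Young, who treated the case $k = 1 < n$.

In $\He^{1}$, where the same authors had ruled out all exponents below $4$, the result holds for the supremum-based $\beta$-numbers, and it passes to all Semmes surfaces. The exponent $4$ also works for graphs of codimension one in every Carnot group of step two.
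\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the approximation of intrinsic Lipschitz graphs by planes in the Heisenberg groups $(\He^{n},d) = (\R^{2n} \times \R,\cdot,d)$. The groups and the graphs are defined in Section \ref{s:prelim}. For now, it is enough to know that a graph $\Gamma$ of codimension $k \in \{1,\ldots,n\}$ is \emph{$N$-regular} with $N = 2n + 2 - k$: it is closed, and $\calH^{N}(\Gamma \cap B(g,r)) \sim r^{N}$ for $g \in \Gamma$ and $0 < r < \diam \Gamma$. A \emph{vertical plane} is a set $\Pi \times \R$, where $\Pi \subset \R^{2n}$ is an affine subspace of codimension $k$.

\begin{definition}[Geometric lemma]\label{d:GL} For an $N$-regular set $E$ and $1 \leq q < \infty$, let
\begin{displaymath} \beta_{q}(g,r) := \inf_{P} \bigg( \frac{1}{r^{N}} \int_{E \cap B(g,r)} \Big( \frac{\dist(g',P)}{r} \Big)^{q} \, d\calH^{N}(g') \bigg)^{1/q}, \end{displaymath}
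where $P$ runs over the vertical planes. For $q = \infty$, use the supremum instead. We write $E \in \GL(p,q)$ if there is a constant $C$ such that
\begin{equation}\label{GL} \int_{0}^{R} \int_{E \cap B(g_{0},R)} \beta_{q}(g,r)^{p} \, d\calH^{N}(g) \, \frac{dr}{r} \leq CR^{N}, \qquad g_{0} \in E, \ 0 < R < \diam E. \end{equation}
\end{definition}

In Euclidean spaces, estimates of this type go back to Dorronsoro \cite{Do} in 1985. His theorem shows that Lipschitz graphs satisfy the analogue of \eqref{GL} with $p = 2$. Jones used such estimates to study the Cauchy transform \cite{Jo1} and to describe the subsets of rectifiable curves \cite{Jo2}. David and Semmes \cite{DS} then showed that the case $p = 2$, the \emph{strong geometric lemma}, characterises uniform rectifiability.

\subsection{Geometric lemmas in $\He^{n}$} Which exponent $p$ is the right one in $\He^{n}$? Intrinsic Lipschitz graphs were introduced by Franchi, Serapioni, and Serra Cassano \cite{FSS}. In codimension one, Chousionis, F\"assler, and Orponen \cite{CFO} proved the \emph{weak} geometric lemma, a substitute for \eqref{GL} with no exponent. Chousionis, Li, and Young \cite{CLY1} obtained $\GL(2,2)$ for $k = 1$ and $n \geq 2$. Later they discovered \cite{CLY2}, using a construction of Naor and Young \cite{NY}, that in $\He^{1}$ the estimate fails for every $p < 4$.

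To our knowledge, it has remained open whether $p = 4$, or any finite exponent, works in $\He^{1}$. The codimensions $2 \leq k \leq n$ have been open as well. There, even almost everywhere differentiability is a difficult theorem, due to Vittone \cite{Vi}. For the remaining graphs, those of low \emph{dimension}, see the recent work of Chen, F\"assler, and Zambanini \cite{CFZ}.

Our main result determines the exponent for all $1 \leq k \leq n$.

\begin{thm}\label{t:main} Let $\Gamma \subset \He^{n}$ be an intrinsic $L$-Lipschitz graph of codimension $k \in \{1,\ldots,n\}$, and set
\begin{displaymath} p := \begin{cases} 2, & \text{if } k < n, \\ 4, & \text{if } k = n. \end{cases} \end{displaymath}
Then $\Gamma \in \GL(p,q)$ for all $q \in [1,\infty]$ satisfying
\begin{equation}\label{range} \frac{1}{q} > \frac{1}{p} - \frac{1}{N}, \end{equation}
with a constant depending only on $n,q$, and $L$. The statement is false for every smaller value of $p$, even if $q = 1$.
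\end{thm}

For $p = 2$, condition \eqref{range} is the familiar Euclidean restriction $q < 2N/(N - 2)$. In $\He^{1}$ we have $p = 4 > 3 = N$, so one may take $q = \infty$.

\subsection{Semmes surfaces, and other groups of step two} A $3$-regular set $E \subset \He^{1}$ has \emph{big pieces of intrinsic Lipschitz graphs} if there are $c,L > 0$ such that for all $g \in E$ and $0 < r < \diam E$, some intrinsic $L$-Lipschitz graph $\Gamma$ satisfies $\calH^{3}(E \cap \Gamma \cap B(g,r)) \geq cr^{3}$. It is a \emph{Semmes surface} if every such ball $B(g,r)$ contains two balls of radius $cr$ which lie in different components of $\He^{1} \setminus E$.

\begin{cor}\label{c:semmes} Every $3$-regular set in $\He^{1}$ with big pieces of intrinsic Lipschitz graphs, and in particular every Semmes surface, belongs to $\GL(4,\infty)$. \end{cor}

Definition \ref{d:GL} makes sense in any Carnot group $\G = \R^{m} \times \R^{\ell}$ of step two, with the vertical planes $\Pi \times \R^{\ell}$ and with $N = m + 2\ell - k$. In codimension one, none of these groups behaves worse than $\He^{1}$:

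\begin{thm}\label{t:stepTwo} Let $\Gamma$ be an intrinsic Lipschitz graph of codimension one in a Carnot group of step two. Then $\Gamma \in \GL(4,q)$ for all $q \in [1,\infty]$ with $1/q > 1/4 - 1/N$. \end{thm}

Our argument does not cover higher steps.

\begin{question} Do intrinsic Lipschitz graphs of codimension one in a Carnot group of step $s$ satisfy a geometric lemma with exponent $2s$? \end{question}

\subsection{An inequality for Burgers' operator} The slope of the intrinsic graph of $v \colon \R^{2} \to \R$ in $\He^{1}$ is given by
\begin{displaymath} \calB v := \partial_{s}v + v\,\partial_{t}v, \end{displaymath}
see \cite{ASV}. The exponent $4$ comes from the following inequality, in which $\Delta_{h}v(s,t) := v(s,t + h) - v(s,t)$.

\begin{thm}\label{t:burgers} There is an absolute constant $C$ such that
\begin{displaymath} \int_{0}^{\infty} \|\Delta_{h}v\|_{L^{4}(\R^{2})}^{4} \, \frac{dh}{h^{3}} \leq C\|\calB v\|_{L^{2}(\R^{2})}^{2}, \qquad v \in C^{\infty}_{c}(\R^{2}). \end{displaymath}
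\end{thm}

\begin{remark} The closest earlier result is the vertical perimeter estimate of Naor and Young \cite{NY}, proven with \emph{foliated corona decompositions}. For intrinsic Lipschitz functions, it bounds a local version of the left hand side with $\|\Delta_{h}v\|_{L^{1}}^{4}$ in place of $\|\Delta_{h}v\|_{L^{4}}^{4}$. In \eqref{GL}, the fourth power sits inside the integral over the graph, so we need the stronger $L^{4}$ estimate. We do not use the results of \cite{NY} to obtain it. \end{remark}

\subsection{Outline of the proof of Theorem \ref{t:main}} Our smoothing step draws on the paper \cite{FO} of F\"assler and Orponen on singular integrals. They identify one-dimensional intrinsic Lipschitz graphs in $\He^{1}$ with \emph{tame maps}, that is, pairs $(\dot{\gamma},\gamma)$ with $\dot{\gamma}$ Lipschitz. The intrinsic Lipschitz condition is nonlinear, but tame maps can be added. They also treat certain surfaces, the \emph{flags}, by foliating them with tame curves and taking the Fourier transform in the vertical variable. Our argument has a similar shape. We borrow their tame maps, although not their singular integral estimates or their corona decomposition.

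The leaves of a flag are vertical translates of each other. A general graph in $\He^{1}$ is still a union of tame curves, but these may merge and branch, and Fubini's theorem is not available for them. In Section \ref{s:tame}, we use the linear structure to repair this: convex combinations of the curves foliate a smooth, compactly supported graph close to the original one. Graphs of higher codimension have many two-dimensional slices to which the same construction applies.

In Section \ref{s:four}, we prove Theorem \ref{t:burgers}. To see where the exponent comes from, note that the gap $h(s) > 0$ between two disjoint tame curves is tame, and
\begin{displaymath} \frac{d}{ds} \frac{\dot{h}^{3}}{h^{2}} = 3\frac{\dot{h}^{2}\ddot{h}}{h^{2}} - 2\frac{\dot{h}^{4}}{h^{3}}. \end{displaymath}
We use a version of this formula for all pairs of leaves at once. It is an identity of K\'arm\'an--Howarth--Monin type. A cubic identity of this kind was used for Besov estimates by Goldman, Josien, and Otto \cite{GJO}; see also Golse and Perthame \cite{GP}. Size estimates are too weak for the term containing $\ddot{h}$, but the vertical Fourier transform shows that its contributions from different scales are almost orthogonal. When $k < n$, a simpler linear estimate takes the place of Theorem \ref{t:burgers}.

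It remains to control the horizontal directions. For $k \geq 2$, the intrinsic gradient of the graph function $u$ contains products $u_{i}\partial_{t}u_{j}$ with no obvious distributional meaning. We only use the symmetric part, which is in divergence form. As in Korn's inequality, this suffices. In Section \ref{s:beta}, we obtain a recursive inequality for the $\beta$-numbers and deduce the packing conditions. Section \ref{s:sharp} contains the sharpness of the exponents and the proof of Corollary \ref{c:semmes}.

\section{Preliminaries on intrinsic Lipschitz graphs}\label{s:prelim}

\subsection{Groups and graphs} A Carnot group of step two can be written as $\G = \R^{m} \times \R^{\ell}$ with
\begin{displaymath} (z,t) \cdot (z',t') = (z + z', t + t' + \tfrac{1}{2}\omega(z,z')). \end{displaymath}
Here $\omega$ is bilinear and skew-symmetric, its values span $\R^{\ell}$, and $|\omega(z,z')| \leq |z||z'|$. We use the dilations $\delta_{r}(z,t) := (rz,r^{2}t)$ and the metric $d(g,g') := \|g^{-1} \cdot g'\|$, where $\|(z,t)\| := \max\{|z|,\sqrt{|t|}\}$. Balls are closed.

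Write $z = (x,\xi) \in \R^{k} \times \R^{m - k}$ in orthonormal coordinates, and assume that $\omega$ vanishes on the first factor. Then $\V := \R^{k} \times \{0\} \times \{0\}$ and $\W := \{x = 0\}$ are subgroups, whose points we denote by $x$ and $w = (\xi,t)$. Every $g \in \G$ splits uniquely as
\begin{equation}\label{split} g = w \cdot x, \qquad \text{and then} \quad |x| \leq \|g\|, \quad \|w\| \leq 2\|g\|. \end{equation}
Given $u \colon \W \to \R^{k}$, let $\Phi(w) := w \cdot u(w)$. The group law gives $\Phi(w_{0})^{-1} \cdot \Phi(w) = \pi_{w_{0}}(w) \cdot (u(w) - u(w_{0}))$, where
\begin{equation}\label{pi} \pi_{w_{0}}(w) := \big(\xi - \xi_{0}, \ t - t_{0} - \tfrac{1}{2}\omega(\xi_{0},\xi) - \omega(u(w_{0}),\xi - \xi_{0})\big) \in \W. \end{equation}

\begin{definition} Let $L \geq 1$. The function $u$ is \emph{intrinsic $L$-Lipschitz} if
\begin{equation}\label{lip} |u(w) - u(w_{0})| \leq L\|\pi_{w_{0}}(w)\|, \qquad w,w_{0} \in \W. \end{equation}
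Then $\Gamma := \Phi(\W)$ is an \emph{intrinsic $L$-Lipschitz graph of codimension $k$}. \end{definition}

Such functions are continuous. In $\He^{n}$ we have $m = 2n$ and $\ell = 1$. After a unitary change of coordinates, $\xi = (y,\zeta) \in \R^{k} \times \R^{2(n - k)}$ and
\begin{displaymath} \omega(z,z') = x \cdot y' - x' \cdot y + \omega(\zeta,\zeta'), \end{displaymath}
where the last term is the standard symplectic form. We treat three cases together:
\begin{itemize}
\item[(H2)] $\G = \He^{n}$, $k < n$, and $p = 2$;
\item[(H4)] $\G = \He^{n}$, $k = n$, and $p = 4$;
\item[(S)] $\G$ is arbitrary, $k = 1$, and $p = 4$.
\end{itemize}
From now on, $u$ is intrinsic $L$-Lipschitz. Implicit constants may depend on $\G,\V,L$, and $q$.

\subsection{Boxes and blow-ups} Let $\rho(w,w_{0}) := d(\Phi(w),\Phi(w_{0}))$. By \eqref{split} and \eqref{lip},
\begin{equation}\label{rho} \tfrac{1}{2}\|\pi_{w_{0}}(w)\| \leq \rho(w,w_{0}) \leq 2L\|\pi_{w_{0}}(w)\|. \end{equation}
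Write $D_{r} := \{w \in \W : \|w\| \leq r\}$, and define the \emph{boxes} $D(w_{0},r) := \pi_{w_{0}}^{-1}(D_{r})$. They are comparable to $\rho$-balls. The map $\pi_{w_{0}}$ is affine with Jacobian $1$, so $|D(w_{0},r)| = cr^{N}$. It follows that $\Gamma$ is $N$-regular, and that $\Phi$ pushes Lebesgue measure to a measure comparable with $\calH^{N}|_{\Gamma}$.

We will also need the estimate
\begin{equation}\label{distance} \dist(w \cdot x,\Gamma) \leq |x - u(w)| \leq (1 + 2L)\dist(w \cdot x,\Gamma). \end{equation}
The first inequality is clear. For the second, apply \eqref{split} to $\Phi(w_{0})^{-1} \cdot w \cdot x = \pi_{w_{0}}(w) \cdot (x - u(w_{0}))$, and then use \eqref{lip}.

Set $\Theta_{w,r} := \pi_{w}^{-1} \circ \delta_{r}$. The \emph{blow-up}
\begin{displaymath} u_{w,r} := r^{-1}[u \circ \Theta_{w,r} - u(w)] \end{displaymath}
has graph $\delta_{1/r}(\Phi(w)^{-1} \cdot \Gamma)$. So it is intrinsic $L$-Lipschitz, it vanishes at $0$, and $\Theta_{w,r}$ sends its boxes of radius $r'$ to boxes of $u$ of radius $rr'$. If $u(0) = 0$, then $D(0,r) = D_{r}$ and $|u(w)| \leq L\|w\|$. In this case, \eqref{pi} bounds the Euclidean distance:
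\begin{equation}\label{euclid} |w - w_{0}| \lesssim \|\pi_{w_{0}}(w)\|, \qquad w_{0} \in D_{1}, \ w \in D(w_{0},1). \end{equation}

\subsection{Parametric $\beta$-numbers} Define
\begin{displaymath} b_{q}(w,r) := \inf_{\Lambda} \, r^{-1 - N/q}\|u - \Lambda\|_{L^{q}(D(w,r))}, \end{displaymath}
where $\Lambda$ runs over the $\R^{k}$-valued affine functions of $\xi$ alone. The choice $\Lambda \equiv u(w)$ shows that $b_{q} \lesssim 1$.

\begin{lemma}\label{l:compare} We have $\beta_{q}(\Phi(w),r) \lesssim b_{q}(w,2r)$ and $b_{1}(w,r) \lesssim \beta_{1}(\Phi(w),2Lr)$. \end{lemma}

\begin{proof} The intrinsic graph of $\Lambda$ is a vertical plane $P$, and $\dist(\Phi,P) \leq |u - \Lambda|$. Together with \eqref{rho}, this gives the first inequality.

For the second, we may assume that $w = 0$, $u(0) = 0$, and $r = 1$. Any vertical plane has the form $P = \{M_{1}x + M_{2}\xi = c\}$, where the matrix $(M_{1} \ M_{2})$ has $k$ orthonormal rows. Then
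\begin{displaymath} \epsilon := \int_{D_{1}} |M_{1}u + M_{2}\xi - c| \, dw \leq \int_{D_{1}} \dist(\Phi(w),P) \, dw. \end{displaymath}
Fix a small constant $\delta \gtrsim 1$. If $|M_{1}^{\top}a| \leq \delta$ for some unit vector $a$, then $|M_{2}^{\top}a| \geq 1/2$. Since $|u| \leq L$ on $D_{1}$, the component of the integrand in direction $a$ shows that $\epsilon \gtrsim 1 \gtrsim b_{1}(0,1)$. Otherwise $\|M_{1}^{-1}\| \leq 1/\delta$, and $\Lambda := M_{1}^{-1}(c - M_{2}\xi)$ gives $b_{1}(0,1) \lesssim \epsilon$. \end{proof}

\section{Slices and tame maps}\label{s:tame}

\subsection{Two-dimensional slices} In $\He^{1}$, condition \eqref{lip} for a function $v \colon \R^{2} \to \R$ reads
\begin{equation}\label{planar} |v(s,t) - v(s_{0},t_{0})| \leq L\max\big\{|s - s_{0}|, \ |t - t_{0} - v(s_{0},t_{0})(s - s_{0})|^{1/2}\big\}. \end{equation}

\begin{definition}[Admissible pairs] A pair of unit vectors $(e,a) \in \R^{m - k} \times \R^{k}$ is \emph{admissible} if, with $T := \omega(a,e)$,
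\begin{displaymath} \omega(x,e) = (a \cdot x)T, \qquad x \in \R^{k}. \end{displaymath}
The corresponding \emph{slice} of $u$ through $w \in \W$ is $v(s,t) := a \cdot u(w \cdot (se,tT))$, $(s,t) \in \R^{2}$. \end{definition}

Every slice satisfies \eqref{planar}. Indeed, $|T| \leq 1$, and for two points of the slice the expression \eqref{pi} equals
\begin{displaymath} \big((s - s_{0})e, \ [t - t_{0} - v(s_{0},t_{0})(s - s_{0})]T\big). \end{displaymath}
We fix a finite family $\calP$ of admissible pairs. In case (S), it consists of the pairs $(e,1)$, where $e$ is a coordinate vector. In cases (H2) and (H4), it contains two kinds of pairs:
\begin{itemize}
\item $a = e_{i}$ or $a = (e_{i} + e_{j})/\sqrt{2}$ with $i \neq j$, and $e$ is the same vector placed in the $y$-variables. Here $T = 1$.
\item $a = e_{j}$, and $e$ is a coordinate vector in the $\zeta$-variables. Here $T = 0$.
\end{itemize}

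\begin{lemma}\label{l:korn} For smooth $U \colon \R^{m - k} \to \R^{k}$, write $\calE U := (\partial_{e}(a \cdot U))_{(e,a) \in \calP}$. Then $|\nabla^{2}U| \lesssim |\nabla \calE U|$ pointwise. \end{lemma}

\begin{proof} In case (S), $\calE U = \nabla U$. In the other cases, $\nabla_{\zeta}U$ and the functions $E_{ij} := \partial_{y_{i}}U_{j} + \partial_{y_{j}}U_{i}$ are linear combinations of the components of $\calE U$. It remains to use the classical identity $2\partial_{y_{i}}\partial_{y_{j}}U_{l} = \partial_{y_{i}}E_{jl} + \partial_{y_{j}}E_{il} - \partial_{y_{l}}E_{ij}$. \end{proof}

\subsection{Foliating by tame curves} We call a $C^{1}$ function $\gamma$ on an interval \emph{$M$-tame} if $\dot{\gamma}$ is $M$-Lipschitz. Up to a factor of $2$ in the constant, this says that $(\dot{\gamma},\gamma)$ is a tame map in the sense of \cite[Section 3.1]{FO}. A \emph{characteristic} of $v$ is a $C^{1}$ solution of $\dot{\gamma}(s) = v(s,\gamma(s))$. The next fact is well known, see for example \cite{BCS,NY}.

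\begin{lemma}\label{l:char} If $v$ satisfies \eqref{planar}, its characteristics are $L^{2}$-tame. Through every point of $\R^{2}$ passes a characteristic defined on all of $\R$. \end{lemma}

\begin{proof} Let $O$ be the maximum of $|\dot{\gamma} - \dot{\gamma}(s_{0})|$ on $[s_{0},s_{0} + h]$. On this interval, $|\gamma(s) - \gamma(s_{0}) - \dot{\gamma}(s_{0})(s - s_{0})| \leq Oh$. So \eqref{planar} gives $O \leq L\max\{h,\sqrt{Oh}\}$, whence $O \leq L^{2}h$. Local solutions exist by Peano's theorem, and tameness prevents them from blowing up. \end{proof}

Smooth approximations of intrinsic Lipschitz functions were constructed in \cite{CMPS}. We also need compact support. Multiplying $v$ by a cut-off function $\chi$ would produce the uncontrolled term $\chi(\chi - 1)v\partial_{t}v$ in $\calB(\chi v)$. We cut off the characteristics instead.

\begin{proposition}\label{p:smooth} Let $R \geq 1$ and $S := [-R,R]^{2}$. Assume that $v$ satisfies \eqref{planar}, and $|v(0,0)| \leq R$. Then there are $C = C(L,R)$ and functions $v^{\epsilon} \in C^{\infty}_{c}(\R^{2})$, supported in $[-C,C]^{2}$, such that $v^{\epsilon} \to v$ uniformly on $S$ as $\epsilon \to 0$, and
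\begin{displaymath} |\calB v^{\epsilon}| \leq C \text{ on } \R^{2}, \qquad |\calB v^{\epsilon}| \leq L^{2} \text{ on } S. \end{displaymath}
\end{proposition}

\begin{proof} Let $S' := [-R - 1,R + 1]^{2}$. By \eqref{planar} and Lemma \ref{l:char}, there is $M = M(L,R) > R$ such that every characteristic meeting $S'$ satisfies $|\gamma|,|\dot{\gamma}| \leq M$ on $[-R - 2,R + 2]$. Fix $0 < \epsilon < 1/4$. Using a fine net in $S'$, choose characteristics $\gamma_{1},\ldots,\gamma_{J}$ with these bounds such that every vertical segment of length $\epsilon$ in $S'$ meets one of them. Two characteristics have the same derivative wherever they meet, so their maximum and minimum are again characteristics. After sorting pointwise, we may therefore assume that $\gamma_{1} \leq \ldots \leq \gamma_{J}$.

Fix a smooth function $\chi$ with $\mathbf{1}_{[-R,R]} \leq \chi \leq \mathbf{1}_{[-R - 1,R + 1]}$, and set $\tilde{\gamma}_{i} := \chi \cdot (\gamma_{i} \ast \eta)$. Here $\eta \geq 0$ is a mollifier supported in $[-1,1]$, so narrow that $\tilde{\gamma}_{i} - \gamma_{i}$ and its derivative are bounded by $\epsilon$ on $[-R,R]$. Add the constant curves $\gamma_{0} = \tilde{\gamma}_{0} := -M$ and $\gamma_{J + 1} = \tilde{\gamma}_{J + 1} := M$. The curves $\tilde{\gamma}_{0} \leq \ldots \leq \tilde{\gamma}_{J + 1}$ are smooth and $C(L,R)$-tame, and they are $L^{2}$-tame on $[-R,R]$.

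Let $\psi$ be smooth and non-decreasing, with $\psi = 0$ on $(-\infty,0]$ and $\psi = 1$ on $[1,\infty)$. Define
\begin{displaymath} F(s,\lambda) := \frac{\epsilon\lambda}{J + 1} - M + \sum_{i = 0}^{J} \psi(\lambda - i)[\tilde{\gamma}_{i + 1}(s) - \tilde{\gamma}_{i}(s)]. \end{displaymath}
Since $\partial_{\lambda}F \geq \epsilon/(J + 1)$, the map $(s,\lambda) \mapsto (s,F(s,\lambda))$ is a diffeomorphism of $\R^{2}$. We define $v^{\epsilon}$ by
\begin{displaymath} v^{\epsilon}(s,F(s,\lambda)) := \partial_{s}F(s,\lambda), \qquad \text{so that} \qquad (\calB v^{\epsilon})(s,F(s,\lambda)) = \partial_{s}^{2}F(s,\lambda). \end{displaymath}
Up to an additive constant, each leaf $F(\cdot,\lambda)$ is a convex combination of two consecutive curves $\tilde{\gamma}_{i}$. This proves the bounds for $\calB v^{\epsilon}$. Moreover, $\partial_{s}F = 0$ unless $|s| \leq R + 1$ and $0 \leq \lambda \leq J + 1$, and then $|F| \leq M + 1$. This bounds the support.

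Finally, let $(s,t) \in S$ and $t = F(s,\lambda)$. As $|t| < M$, we have $\lambda \in [i,i + 1]$ for some $0 \leq i \leq J$, and
\begin{displaymath} \gamma_{i}(s) - \epsilon \leq t \leq \gamma_{i + 1}(s) + 2\epsilon. \end{displaymath}
Each of the intervals $[t - 4\epsilon,t - 3\epsilon]$ and $[t + 3\epsilon,t + 4\epsilon]$ contains one of the numbers $\gamma_{1}(s),\ldots,\gamma_{J}(s)$. By the ordering, $1 \leq i < J$, and both $\gamma_{i}(s)$ and $\gamma_{i + 1}(s)$ lie within $4\epsilon$ of $t$. The value $v^{\epsilon}(s,t)$ is within $\epsilon$ of a convex combination of $v(s,\gamma_{i}(s))$ and $v(s,\gamma_{i + 1}(s))$. The convergence now follows from the uniform continuity of $v$ on $S'$. \end{proof}

\subsection{The strain} For $e \in \R^{m - k}$, let $X_{e} := \partial_{e} + \tfrac{1}{2}\omega(\xi,e) \cdot \nabla_{t}$ be the associated left invariant vector field on $\W$. Write also $\partial_{T} := T \cdot \nabla_{t}$. The \emph{strain} of $u$ is the distribution $\sigma(u)$ with components
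\begin{displaymath} \sigma_{e,a}(u) := X_{e}(a \cdot u) + \tfrac{1}{2}\partial_{T}[(a \cdot u)^{2}], \qquad (e,a) \in \calP, \ T = \omega(a,e). \end{displaymath}

\begin{lemma}\label{l:strain} We have $\|\sigma(u)\|_{L^{\infty}} \lesssim 1$, and $\sigma(u_{w,r}) = \sigma(u) \circ \Theta_{w,r}$. \end{lemma}

\begin{proof} If $T = 0$, then $u$ is $L$-Lipschitz along the integral curves of $X_{e}$. If $T \neq 0$, apply Proposition \ref{p:smooth} to a slice $v$, with $R$ arbitrarily large. In the limit $\epsilon \to 0$, we find that $|\partial_{s}v + \tfrac{1}{2}\partial_{t}(v^{2})| \leq L^{2}$ in the sense of distributions. On the left cosets of the subgroup $\{(se,tT) : s,t \in \R\}$, the fields $\partial_{s},\partial_{t}$ are $X_{e},\partial_{T}$. Integrating over the cosets gives $|\sigma_{e,a}(u)| \leq L^{2}$.

The behaviour under dilations is clear, so let $r = 1$. Write $c := u(w)$ and $\tilde{u} := u_{w,1}$, so that $u = \tilde{u} \circ \pi_{w} + c$. By \eqref{pi} and admissibility,
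\begin{align*} X_{e}(a \cdot u) & = [X_{e}(a \cdot \tilde{u}) - (a \cdot c)\partial_{T}(a \cdot \tilde{u})] \circ \pi_{w},\\
\tfrac{1}{2}\partial_{T}[(a \cdot u)^{2}] & = [\tfrac{1}{2}\partial_{T}[(a \cdot \tilde{u})^{2}] + (a \cdot c)\partial_{T}(a \cdot \tilde{u})] \circ \pi_{w}. \end{align*}
Adding these equations gives the claim. \end{proof}

\section{The exponent $4$ appears}\label{s:four}

\subsection{Proof of Theorem \ref{t:burgers}} Fix $v \in C^{\infty}_{c}(\R^{2})$, and abbreviate $f := \calB v$ and $v_{h} := \Delta_{h}v$. Set
\begin{displaymath} V(h) := h^{-1/2}\|v_{h}\|_{4} \quad \text{and} \quad I := \int_{0}^{\infty} V(h)^{4} \, \frac{dh}{h}. \end{displaymath}
Since $\|v_{h}\|_{4} \leq C_{v}\min\{h,1\}$, the integral $I$ is finite. It thus suffices to show that $I \lesssim \|f\|_{2}I^{1/2}$.

Subtract the equations $\calB v = f$ at $(s,t + h)$ and at $(s,t)$. Since $\partial_{h}v_{h}(s,t) = \partial_{t}v(s,t + h)$, the result is
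\begin{displaymath} \partial_{s}v_{h} + v\,\partial_{t}v_{h} + v_{h}\partial_{h}v_{h} = \Delta_{h}f. \end{displaymath}
We multiply by $v_{h}^{2}$ and use $\partial_{t}v = \partial_{h}v_{h} - \partial_{t}v_{h}$ to put the left hand side in divergence form:
\begin{displaymath} \partial_{s}\Big(\frac{v_{h}^{3}}{3}\Big) + \partial_{t}\Big(\frac{v\,v_{h}^{3}}{3} + \frac{v_{h}^{4}}{12}\Big) + \partial_{h}\Big(\frac{v_{h}^{4}}{6}\Big) = v_{h}^{2}\,\Delta_{h}f. \end{displaymath}
Integrating over $\R^{2}$ gives $\partial_{h}\|v_{h}\|_{4}^{4} = 6\langle v_{h}^{2},\Delta_{h}f \rangle$. We then integrate by parts in $h$, with no boundary terms, to obtain
\begin{equation}\label{KHM} I = \frac{1}{2}\int_{0}^{\infty} \partial_{h}\|v_{h}\|_{4}^{4} \, \frac{dh}{h^{2}} = 3\int_{0}^{\infty} \frac{\langle v_{h}^{2},\Delta_{h}f \rangle}{h} \, \frac{dh}{h}. \end{equation}

Now take the Fourier transform in $t$, with dual variable $\tau$. The operator $\Delta_{h}$ has the multiplier $e^{2\pi i h\tau} - 1$. For $\lambda > 0$, let $P_{\lambda}$ be the orthogonal projection to the frequencies $1/4 \leq \lambda|\tau| \leq 1/2$. Then
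\begin{equation}\label{LP} \int_{0}^{\infty} P_{\lambda} \, \frac{d\lambda}{\lambda} = (\log 2)\,\mathrm{Id} \quad \text{weakly}, \qquad \text{and} \qquad \int_{0}^{\infty} \|P_{\lambda}f\|_{2}^{2} \, \frac{d\lambda}{\lambda} = (\log 2)\|f\|_{2}^{2}. \end{equation}
If $h \leq \lambda$, we use $\|\Delta_{h}P_{\lambda}f\|_{2} \leq \pi(h/\lambda)\|P_{\lambda}f\|_{2}$ and $\|v_{h}^{2}\|_{2} = hV(h)^{2}$. If $h > \lambda$, we use $\|\Delta_{h}P_{\lambda}f\|_{2} \leq 2\|P_{\lambda}f\|_{2}$, and let the projection act on $v_{h}^{2}$ as well. On the frequencies of $P_{\lambda}$ we have $|e^{2\pi i\lambda\tau} - 1| \geq 1$. Since also $\Delta_{\lambda}v_{h} = \Delta_{h}v_{\lambda}$,
\begin{displaymath} \|P_{\lambda}(v_{h}^{2})\|_{2} \leq \|\Delta_{\lambda}(v_{h}^{2})\|_{2} \leq 2\|v_{h}\|_{4}\|\Delta_{h}v_{\lambda}\|_{4} \leq 4\sqrt{h\lambda}\,V(h)V(\lambda). \end{displaymath}
In both cases,
\begin{displaymath} \frac{|\langle v_{h}^{2},\Delta_{h}P_{\lambda}f \rangle|}{h} \lesssim \min\Big\{\frac{h}{\lambda},\frac{\lambda}{h}\Big\}^{1/2}\,\|P_{\lambda}f\|_{2}\,[V(h)^{2} + V(\lambda)^{2}]. \end{displaymath}
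The first factor on the right has integral $4$ against either $dh/h$ or $d\lambda/\lambda$. So \eqref{KHM}, \eqref{LP}, and Cauchy--Schwarz yield $I \lesssim \|f\|_{2}I^{1/2}$, with an absolute constant. \qed

\subsection{Vertical oscillation of intrinsic Lipschitz functions} We return to the function $u$. For $T \in \R^{\ell}$, write $\Delta_{T}u(\xi,t) := u(\xi,t + T) - u(\xi,t)$.

\begin{proposition}\label{p:vertical} In each of the cases \textup{(H2), (H4)}, and \textup{(S)}, there is a basis $T_{1},\ldots,T_{\ell}$ of $\R^{\ell}$, depending only on $\G,\V,L$, whose elements $T$ satisfy
\begin{equation}\label{vertical} \int_{0}^{R^{2}} \int_{D(w_{0},R)} \Big( \frac{|\Delta_{hT}u(w)|}{\sqrt{h}} \Big)^{p} \, dw \, \frac{dh}{h} \lesssim R^{N}, \qquad w_{0} \in \W, \ R > 0. \end{equation}
\end{proposition}

\begin{proof} After a blow-up, we may assume that $w_{0} = 0$, $u(0) = 0$, and $R = 1$.

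\emph{Case} (H2). The required inequality is due to Austin, Naor, and Tessera \cite{ANT}, but the proof is short. Let $X,Y$ be left invariant horizontal unit fields on $\He^{n - k}$ with $[X,Y] = \partial_{t}$, and let $F \in C_{c}^{\infty}(\He^{n - k})$. After the Fourier transform in $t$, the fields become skew-symmetric operators $X_{\tau},Y_{\tau}$ on $L^{2}(d\zeta)$ with commutator $2\pi i\tau$. Hence $\pi|\tau|\|\hat{F}(\tau)\|_{2}^{2} \leq \|X_{\tau}\hat{F}(\tau)\|_{2}\|Y_{\tau}\hat{F}(\tau)\|_{2}$, and
\begin{displaymath} \int_{0}^{\infty} \|\Delta_{h}F\|_{2}^{2} \, \frac{dh}{h^{2}} = c\int |\tau|\|\hat{F}(\tau)\|_{2}^{2} \, d\tau \lesssim \|XF\|_{2}\|YF\|_{2}. \end{displaymath}
By mollification, this extends to compactly supported Lipschitz functions. For $y$ fixed, \eqref{lip} says that $(\zeta,t) \mapsto u(y,\zeta,t)$ is $L$-Lipschitz on $\He^{n - k}$. Multiply its components by a fixed cut-off function, apply the inequality, and integrate over $|y| \leq 1$. This gives \eqref{vertical} with $T = 1$.

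\emph{Case} (H4). Consider first any admissible pair $(e,a)$ in any $\G$, and let $T = \omega(a,e)$. A slice $v$ through a point $w \in D_{2}$ satisfies \eqref{planar} and $|v(0,0)| \leq 2L$. Proposition \ref{p:smooth}, Theorem \ref{t:burgers}, and Fatou's lemma show that
\begin{displaymath} \int_{0}^{1} \int_{[0,1]^{2}} |\Delta_{h}v|^{4} \, ds \, dt \, \frac{dh}{h^{3}} \lesssim \liminf_{\epsilon \to 0} \|\calB v^{\epsilon}\|_{2}^{2} \lesssim 1. \end{displaymath}
We integrate this over $w \in D_{2}$. Right translations preserve Lebesgue measure on $\W$, and $D_{1} \subset D_{2} \cdot (se,tT)$ for $s,t \in [0,1]$. Therefore
\begin{equation}\label{component} \int_{0}^{1} \int_{D_{1}} |\Delta_{hT}(a \cdot u)|^{4} \, dw \, \frac{dh}{h^{3}} \lesssim 1. \end{equation}
In case (H4), this applies with $T = 1$ and $a = e_{1},\ldots,e_{n}$, and \eqref{vertical} follows.

\emph{Case} (S). Let $e_{1}$ be the unit vector spanning $\V$. By \eqref{component}, the estimate \eqref{vertical} holds for $T = \omega(e_{1},e)$, whenever $e \perp e_{1}$ is a unit vector. These vectors need not span $\R^{\ell}$, so we vary the direction of the graph. By \eqref{distance},
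\begin{displaymath} |\Delta_{hT}u(w)| \sim \dist(\Phi(w) \cdot (0,hT),\Gamma). \end{displaymath}
Consequently, the validity of \eqref{vertical} for all $w_{0}$ and $R$ is a property of $T$, $\Gamma$, and $\calH^{N}|_{\Gamma}$, and does not depend on the splitting.

Let $e' \in \R^{m}$ be a unit vector with $|e' - e_{1}| \leq (8L)^{-2}$, so that $\|(se') \cdot (-se_{1})\| \leq |s|/(8L)$ for $s \in \R$. We claim that $\Gamma$ is an intrinsic $8L$-Lipschitz graph in the direction $e'$. Let $g \in \Gamma^{-1} \cdot \Gamma$, and write $g = w \cdot x = w' \cdot (se')$ in the old and the new splitting. Then $|s| \leq \|g\|$, and \eqref{rho} and \eqref{split} give
\begin{displaymath} \frac{\|g\|}{4L} \leq \frac{\|w\|}{2} \leq \|g \cdot (-se_{1})\| \leq \|w'\| + \frac{\|g\|}{8L}. \end{displaymath}
So $|s| \leq 8L\|w'\|$, which is the Lipschitz condition. We must also check that every line $s \mapsto g \cdot (se')$, $g \in \G$, meets $\Gamma$. Write $g \cdot (se') = w(s) \cdot x(s)$. Then $x(s) = s(e' \cdot e_{1}) + O(1)$, whereas
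\begin{displaymath} |u(w(s))| \leq L\|w(s)\| \leq 2L\|g \cdot (se') \cdot (-se_{1})\| \leq 2L\|g\| + |s|/4. \end{displaymath}
Thus the continuous function $x(s) - u(w(s))$ changes sign, and the claim follows.

We conclude that \eqref{vertical} holds for $T = \omega(e',e)$, whenever $e'$ is as above and $e \perp e'$ is a unit vector. The vectors $e'$ span $\R^{m}$, and $\omega(e',e') = 0$. So these vectors $T$ span $\R^{\ell}$. \end{proof}

\section{From vertical oscillation to $\beta$-numbers}\label{s:beta}

\subsection{Two auxiliary coefficients} We say that a function $F \geq 0$ on $\W \times (0,\infty)$ is \emph{Carleson} if
\begin{displaymath} \int_{0}^{R} \int_{D(w_{0},R)} F(w,r) \, dw \, \frac{dr}{r} \lesssim R^{N}, \qquad w_{0} \in \W, \ R > 0. \end{displaymath}
With the basis from Proposition \ref{p:vertical}, define
\begin{align*} \osc(w,r) & := \frac{1}{r^{N + 3}} \sum_{i = 1}^{\ell} \int_{0}^{r^{2}} \int_{D(w,r)} |\Delta_{hT_{i}}u(w')| \, dw' \, dh,\\
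\alpha(w,r) & := \sup_{\varphi} \Big| \int_{\W} \sigma(u_{w,r})\,\varphi \Big|. \end{align*}
The supremum runs over the functions $\varphi \in C^{1}(\W)$ supported in $D_{1}$ with $\|\varphi\|_{C^{1}} \leq 1$ and $\int \varphi = 0$. The coefficients $\osc$, $\alpha$, and $b_{q}$ are invariant under blow-ups. The first is a parametric version of the vertical oscillation in \cite{FO2}. The second is modelled on Wilson's intrinsic square function \cite{Wi} and Tolsa's $\alpha$-numbers \cite{To}.

\begin{lemma}\label{l:carleson} The functions $\osc^{p}$ and $\alpha^{p}$ are Carleson. \end{lemma}

\begin{proof} By \eqref{rho}, we have
\begin{equation}\label{fubini} |\{w : w' \in D(w,r)\}| \lesssim r^{N}, \qquad w' \in \W. \end{equation}
So, by the inequalities of Jensen and \eqref{fubini}, the integral of $\osc^{p}$ over $D(w_{0},R) \times (0,R)$ is at most a constant times
\begin{displaymath} \sum_{i} \int_{0}^{R^{2}} \int_{D(w_{0},CR)} |\Delta_{hT_{i}}u(w')|^{p} \, dw' \int_{\sqrt{h}}^{\infty} \frac{dr}{r^{p + 3}} \, dh. \end{displaymath}
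This is $\lesssim R^{N}$ by Proposition \ref{p:vertical}.

Since $\alpha \lesssim 1$ and $p \geq 2$, it remains to consider $\alpha^{2}$. The supremum may be restricted to a fixed countable family. Hence we can choose $\varphi$, depending measurably on $(w,r)$, which attains at least half of it. Put $\varphi_{w,r} := \varphi \circ \Theta_{w,r}^{-1}$ and $SF(w,r) := r^{-N}\int F\varphi_{w,r}$. Then $\alpha \leq 2|S\sigma(u)|$ by Lemma \ref{l:strain}.

The function $\varphi_{w,r}$ is supported in $D(w,r)$, is bounded by $1$, and has mean zero. By \eqref{euclid}, it is $C/r$-Lipschitz in the metric $\rho$. For $r' \leq r$, it follows that
\begin{displaymath} \frac{1}{(rr')^{N}} \Big| \int \varphi_{w,r}\,\varphi_{w',r'} \Big| \lesssim \frac{r'}{r} \cdot \frac{\mathbf{1}_{\{\rho(w,w') \leq Cr\}}}{r^{N}}. \end{displaymath}
This bounds the kernel of $SS^{\ast}$. By Schur's test, $S$ is bounded from $L^{2}(\W)$ to $L^{2}(dw\,dr/r)$. We finish by applying $S$ to the components of $\sigma(u)\mathbf{1}_{D(w_{0},CR)}$. \end{proof}

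\subsection{A recursive inequality} Since $b_{q} \lesssim b_{p}$ for $q \leq p$, we may assume that $p \leq q \leq \infty$. We abbreviate $b := b_{q}$. Condition \eqref{range} says precisely that
\begin{displaymath} \kappa := p + \frac{pN}{q} - N > 0. \end{displaymath}

\begin{proposition}\label{p:recursion} There are constants $A \geq 1$ and $\theta_{0} > 0$ such that for all $0 < \theta \leq \theta_{0}$, $w \in \W$, and $r > 0$,
\begin{equation}\label{recursion} b(w,r)^{p} \lesssim \frac{\theta^{\kappa}}{r^{N}} \int_{D(w,2r)} b(w',A\theta r)^{p} \, dw' + C_{\theta}\,[\osc(w,Ar) + \alpha(w,Ar)]^{p}. \end{equation}
The implicit constant does not depend on $\theta$. \end{proposition}

We first check that this is enough.

\begin{proof}[Proof of the estimates in Theorems \ref{t:main} and \ref{t:stepTwo}, assuming Proposition \ref{p:recursion}] For $0 < \delta < 1$, let
\begin{displaymath} J_{\delta} := \sup_{w_{0},R} \frac{1}{R^{N}} \int_{\delta R}^{R} \int_{D(w_{0},R)} b(w,r)^{p} \, dw \, \frac{dr}{r}. \end{displaymath}
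This is finite, since $b \lesssim 1$. Take $\theta \leq \min\{\theta_{0},1/(2A)\}$, and integrate \eqref{recursion} over $D(w_{0},R) \times (\delta R,R)$. The second term contributes $\lesssim C_{\theta}R^{N}$ by Lemma \ref{l:carleson}. By \eqref{fubini}, the first one contributes at most a constant times
\begin{displaymath} \theta^{\kappa} \int_{A\theta\delta R}^{R} \int_{D(w_{0},CR)} b(w',r)^{p} \, dw' \, \frac{dr}{r} \lesssim \theta^{\kappa}\,[J_{\delta} + \log(1/\theta)]\,R^{N}. \end{displaymath}
Here we covered $D(w_{0},CR)$ by boundedly many boxes of radius $R$, and used $b \lesssim 1$ for $r < \delta R$. Thus $J_{\delta} \leq C\theta^{\kappa}J_{\delta} + C'_{\theta}$, where $C$ is independent of $\theta$, and both constants are independent of $\delta$. Fix $\theta$ so that $C\theta^{\kappa} \leq 1/2$. Then $J_{\delta} \leq 2C'_{\theta}$, and letting $\delta \to 0$ shows that $b^{p}$ is Carleson. Now \eqref{GL} follows from Lemma \ref{l:compare}. \end{proof}

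\subsection{Proof of Proposition \ref{p:recursion}} We may assume that $w = 0$, $u(0) = 0$, and $r = 1$. By \eqref{euclid}, we can choose $\theta_{0} < 1$ so that $D(w,\theta) \subset D_{2}$ for all $w \in D_{1}$ and $\theta \leq \theta_{0}$. Let $A$ be a large constant, and write
\begin{displaymath} \epsilon := \osc(0,A) + \alpha(0,A). \end{displaymath}
Fix smooth, even, non-negative functions $\eta$ on $\R^{m - k}$ and $\chi$ on $\R^{\ell}$, with integral $1$ and with support in the open unit balls. We use a vertical average, and an average at scale $\theta$:
\begin{displaymath} U(\xi) := \int u(\xi,t)\chi(t) \, dt, \qquad MF(w) := \iint F(\Theta_{w,\theta}(\xi',t'))\,\eta(\xi')\chi(t') \, d\xi' \, dt'. \end{displaymath}
The second one satisfies
\begin{equation}\label{M} |MF(w)| \lesssim \theta^{-N}\int_{D(w,\theta)} |F|. \end{equation}
For $w = (\xi,t)$, the first coordinate of $\Theta_{w,\theta}(\xi',t')$ is $\xi + \theta\xi'$. So, if $F$ only depends on $\xi$, then $MF$ is the Euclidean convolution $F \ast \eta_{\theta}$, where $\eta_{\theta} := \theta^{k - m}\eta(\cdot/\theta)$. In particular, $M\Lambda = \Lambda$ for affine functions $\Lambda$ of $\xi$. We will estimate the three terms in
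\begin{equation}\label{three} u - \Lambda = (u - Mu) + M(u - U) + (MU - \Lambda). \end{equation}

\subsubsection{The first term} Cover $D_{1}$ by boxes $D^{i} := D(w_{i},\theta) \subset D_{2}$ with $w_{i} \in D_{1}$ and with bounded overlap. If $A$ is large, then $D^{i} \cup D(w,\theta) \subset D(w',A\theta)$ for all $w,w' \in D^{i}$. For every affine $\Lambda'$ we have $u - Mu = (u - \Lambda') - M(u - \Lambda')$. Hence \eqref{M} and H\"older's inequality give
\begin{displaymath} \|u - Mu\|_{L^{q}(D^{i})} \lesssim \theta^{1 + N/q}\,b(w',A\theta), \qquad w' \in D^{i}. \end{displaymath}
Raise this to the power $p$, average over $w' \in D^{i}$, and sum over $i$. Since $q \geq p$,
\begin{equation}\label{term1} \|u - Mu\|_{L^{q}(D_{1})}^{p} \leq \sum_{i} \|u - Mu\|_{L^{q}(D^{i})}^{p} \lesssim \theta^{\kappa}\int_{D_{2}} b(w',A\theta)^{p} \, dw'. \end{equation}

\subsubsection{The second term} Every $T \in \R^{\ell}$ with $|T| \leq 5$ has the form $\sum h_{i}T_{i}$ with $|h_{i}| \lesssim 1$. We split $\Delta_{T}u$ accordingly into $\ell$ differences, and translate each of them in $t$. For $A$ large enough, this gives
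\begin{equation}\label{uU} \int_{D_{2}} |u - U| \lesssim \int_{|T| \leq 5} \int_{D_{2}} |\Delta_{T}u| \, dw \, dT \lesssim \osc(0,A) \leq \epsilon. \end{equation}
By \eqref{M}, it follows that
\begin{equation}\label{term2} \|M(u - U)\|_{L^{\infty}(D_{1})} \lesssim \theta^{-N}\epsilon. \end{equation}

\subsubsection{The third term} Let $\psi = \psi(\xi)$ be smooth and supported in $\{|\xi| \leq 2\}$, with $\int \psi = 0$. For $(e,a) \in \calP$, the definition of the strain gives
\begin{displaymath} \int \sigma_{e,a}(u)\,\psi\chi = \langle \partial_{e}(a \cdot U),\psi \rangle - \frac{1}{2}\int \psi\,\big[(a \cdot u)\,\omega(\xi,e) \cdot \nabla\chi + (a \cdot u)^{2}\,\partial_{T}\chi\big]. \end{displaymath}
The left hand side is $O(\|\psi\|_{C^{1}}\alpha(0,A))$. The last integral would vanish if $u$ were replaced by $U$, because $\int \nabla\chi = 0$. As $|u|,|U| \lesssim 1$ on $D_{2}$, this integral is $O(\|\psi\|_{\infty}\epsilon)$ by \eqref{uU}. Therefore
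\begin{displaymath} |\langle \calE U,\psi \rangle| \lesssim \|\psi\|_{C^{1}}\,\epsilon. \end{displaymath}
We apply this to the first order partial derivatives of $\eta_{\theta}(\xi - \cdot)$, with $|\xi| \leq 1$. The conclusion is that $|\nabla\calE(MU)| \leq C_{\theta}\epsilon$ on the unit ball. By Lemma \ref{l:korn}, also $|\nabla^{2}(MU)| \lesssim C_{\theta}\epsilon$ there. Taking for $\Lambda$ the first order Taylor polynomial of $MU$ at $0$, we obtain
\begin{equation}\label{term3} \|MU - \Lambda\|_{L^{\infty}(D_{1})} \lesssim C_{\theta}\epsilon. \end{equation}
Inserting \eqref{term1}, \eqref{term2}, and \eqref{term3} into \eqref{three} proves \eqref{recursion}. \qed

\section{Sharpness and big pieces}\label{s:sharp}

\subsection{Sharpness of the exponents} We now prove the last assertion of Theorem \ref{t:main}. By Lemma \ref{l:compare}, we may work with $b_{1}$ in place of $\beta_{1}$.

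Let $k = n$. Chousionis, Li, and Young \cite[Theorem 1.2]{CLY2} constructed a radius $R > 0$ and graphs $\Gamma_{j} \ni 0$ in $\He^{1}$, with a common intrinsic Lipschitz constant, such that
\begin{displaymath} \lim_{j \to \infty} \int_{0}^{R} \int_{\Gamma_{j} \cap B(0,R)} \beta_{1}(g,r)^{p} \, d\calH^{3}(g) \, \frac{dr}{r} = \infty, \qquad 2 \leq p < 4. \end{displaymath}
Since $\beta_{1} \lesssim 1$, the same holds for $0 < p < 2$. Let $v$ be the function whose graph is $\Gamma_{j}$, and define $u(y,t) := (v(y_{1},t),0,\ldots,0)$. By \eqref{pi} and \eqref{planar}, $u$ is intrinsic Lipschitz in $\He^{n}$ with the same constant as $v$. The box $D((y,t),r)$ of $u$ contains the product of the box $D((y_{1},t),r/2)$ of $v$ with a ball of radius $r/2$ in the variables $y_{2},\ldots,y_{n}$. Freezing these variables, we find
\begin{displaymath} b_{1}^{u}((y,t),r) \gtrsim b_{1}^{v}((y_{1},t),r/2). \end{displaymath}
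So the constants in \eqref{GL} blow up in $\He^{n}$, too, for every $p < 4$.

Let $k < n$. If $F \colon \R \to \R$ is $1$-Lipschitz, then $u := (F(y_{1}),0,\ldots,0)$ is intrinsic $1$-Lipschitz. As above, $b_{1}(w,r)$ dominates the Euclidean $L^{1}$-based $\beta$-number of $F$ on $[y_{1} - r/2,y_{1} + r/2]$. It remains to recall the standard example. Let $1/\epsilon \in \mathbb{N}$, and let $F'$ be $\epsilon$ times the sum of the Rademacher functions on $[0,1]$, stopped when the result reaches $\pm 1$. On every dyadic interval where the sum has not yet stopped, the $\beta$-number of $F$ is $\gtrsim \epsilon$. The total length of these intervals is the expected stopping time, $\epsilon^{-2}$. So the constant in \eqref{GL} is $\gtrsim \epsilon^{p - 2}$, which is unbounded for $p < 2$. The proof of Theorem \ref{t:main} is complete. \qed

\subsection{Proof of Corollary \ref{c:semmes}} We quote two results. The first is the stability of geometric lemmas under big pieces. It originates in the work of David and Semmes, and was proven in metric spaces, for an arbitrary family of approximating sets, by Bortz, Hoffman, Hofmann, Luna-Garcia, and Nystr\"om \cite{BHHLN}. It says that if \eqref{range} holds, and an $N$-regular set $E$ has big pieces of uniformly $N$-regular sets which lie in $\GL(p,q)$ with uniform constants, then $E \in \GL(p,q)$. By Theorem \ref{t:main}, this applies to intrinsic $L$-Lipschitz graphs in $\He^{1}$, with $(N,p,q) = (3,4,\infty)$.

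The second is the theorem of F\"assler, Orponen, and Rigot \cite{FOR} that Semmes surfaces have big pieces of intrinsic Lipschitz graphs. It makes no difference if the graphs are initially defined over subsets of $\W$, since they extend to all of $\W$ with controlled constants, see \cite{Vi}. \qed

\begin{thebibliography}{99}

\bibitem{ASV} L. Ambrosio, F. Serra Cassano, and D. Vittone. Intrinsic regular hypersurfaces in Heisenberg groups. \emph{J. Geom. Anal.} 16 (2006).

\bibitem{ANT} T. Austin, A. Naor, and R. Tessera. Sharp quantitative nonembeddability of the Heisenberg group into superreflexive Banach spaces. \emph{Groups Geom. Dyn.} 7 (2013).

\bibitem{BCS} F. Bigolin, L. Caravenna, and F. Serra Cassano. Intrinsic Lipschitz graphs in Heisenberg groups and continuous solutions of a balance equation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 32 (2015).

\bibitem{BHHLN} S. Bortz, J. Hoffman, S. Hofmann, J. L. Luna-Garcia, and K. Nystr\"om. Coronizations and big pieces in metric spaces. \emph{Ann. Inst. Fourier} 72 (2022).

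\bibitem{CFZ} Y. Chen, K. F\"assler, and K. Zambanini. On low-dimensional uniform rectifiability in Heisenberg groups -- Part 2. arXiv:2608.30269.

\bibitem{CFO} V. Chousionis, K. F\"assler, and T. Orponen. Intrinsic Lipschitz graphs and vertical $\beta$-numbers in the Heisenberg group. \emph{Amer. J. Math.} 141 (2019).

\bibitem{CLY1} V. Chousionis, S. Li, and R. Young. The strong geometric lemma for intrinsic Lipschitz graphs in Heisenberg groups. \emph{J. Reine Angew. Math.} 784 (2022).

\bibitem{CLY2} V. Chousionis, S. Li, and R. Young. The Riesz transform on intrinsic Lipschitz graphs in the Heisenberg group. arXiv:2207.03013.

\bibitem{CMPS} G. Citti, M. Manfredini, A. Pinamonti, and F. Serra Cassano. Smooth approximation for intrinsic Lipschitz functions in the Heisenberg group. \emph{Calc. Var. Partial Differential Equations} 49 (2014).

\bibitem{DS} G. David and S. Semmes. Singular integrals and rectifiable sets in $\R^{n}$: Beyond Lipschitz graphs. \emph{Ast\'erisque} 193 (1991).

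\bibitem{Do} J. R. Dorronsoro. A characterization of potential spaces. \emph{Proc. Amer. Math. Soc.} 95 (1985).

\bibitem{FO} K. F\"assler and T. Orponen. Singular integrals on regular curves in the Heisenberg group. \emph{J. Math. Pures Appl.} 153 (2021).

\bibitem{FO2} K. F\"assler and T. Orponen. Riesz transform and vertical oscillation in the Heisenberg group. arXiv:1810.13122.

\bibitem{FOR} K. F\"assler, T. Orponen, and S. Rigot. Semmes surfaces and intrinsic Lipschitz graphs in the Heisenberg group. \emph{Trans. Amer. Math. Soc.} 373 (2020).

\bibitem{FSS} B. Franchi, R. Serapioni, and F. Serra Cassano. Intrinsic Lipschitz graphs in Heisenberg groups. \emph{J. Nonlinear Convex Anal.} 7 (2006).

\bibitem{GJO} M. Goldman, M. Josien, and F. Otto. New bounds for the inhomogenous Burgers and the Kuramoto--Sivashinsky equations. \emph{Comm. Partial Differential Equations} 40 (2015).

\bibitem{GP} F. Golse and B. Perthame. Optimal regularizing effect for scalar conservation laws. \emph{Rev. Mat. Iberoam.} 29 (2013).

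\bibitem{Jo1} P. W. Jones. Square functions, Cauchy integrals, analytic capacity, and harmonic measure. In \emph{Harmonic analysis and partial differential equations}, Lecture Notes in Math. 1384, Springer, 1989.

\bibitem{Jo2} P. W. Jones. Rectifiable sets and the traveling salesman problem. \emph{Invent. Math.} 102 (1990).

\bibitem{NY} A. Naor and R. Young. Foliated corona decompositions. \emph{Acta Math.} 229 (2022).

\bibitem{To} X. Tolsa. Uniform rectifiability, Calder\'on--Zygmund operators with odd kernel, and quasiorthogonality. \emph{Proc. Lond. Math. Soc.} 98 (2009).

\bibitem{Vi} D. Vittone. Lipschitz graphs and currents in Heisenberg groups. \emph{Forum Math. Sigma} 10 (2022).

\bibitem{Wi} M. Wilson. The intrinsic square function. \emph{Rev. Mat. Iberoam.} 23 (2007).

\end{thebibliography}

\end{document}
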